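\documentclass[reqno,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\U}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
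\newcommand{\Fct}{\mathrm{Fct}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cro}{\mathrm{cr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sat}{\mathrm{sat}}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title{\LARGE\bfseries Polynomial coefficient systems for the mapping class groups and embedding calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, over any commutative ring, the polynomial coefficient systems which occur in twisted (co)homological stability for the mapping class groups of surfaces. At the level of chain complexes, they are exactly the polynomial functors of embedding calculus: a system of degree at most $d$ extends uniquely to such a functor on all surfaces, and amounts to a module over a category of at most $d$ framed little discs. We deduce that all polynomial systems are built from the homology of configuration spaces, and we compute the integral $\Ext$-groups between the tensor powers of the first homology of the surfaces. We also answer a question of Kawazumi and Souli\'e, by exhibiting a system of degree $2$ whose stable cohomology is not free even after inverting all the Mumford-Morita-Miller classes.
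\end{abstract}

\section*{Introduction}

Let $\Sigma_{g,1}$ be the compact connected oriented surface of genus $g\geq0$ with one boundary component, and let $\Gamma_{g,1}$ be its mapping class group. Since the work of Ivanov \cite{Iva}, the stable twisted (co)homology of these groups has mostly been studied for \emph{polynomial} coefficient systems; see \cite{Loo,Kaw,RWW,KRW} for instance. Kawazumi and Souli\'e \cite{KS} analyse one such family, the exterior powers of the first homology $\tilde H$ of the unit tangent bundle. Their results are all governed by one non-split extension, that of $H:=H_1(\Sigma_{g,1})$ by a trivial module. To go beyond examples, one needs to know what the polynomial systems are and how they extend one another. In this paper, we answer these two questions over any commutative ring $R$; see Theorems~\ref{thmA}--\ref{thmC} below.

\paragraph*{Polynomial coefficient systems.}
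A \emph{covariant system} is a functor from the category $\U\cM_2$ of \cite[\S5.6]{RWW} and \cite[\S1.2]{KS} to $R$-modules. It consists of $\Gamma_{g,1}$-representations $F(g)$ and equivariant maps $F(g)\to F(1+g)$, such that $\Gamma_{h,1}$ acts trivially on the image of $F(g)$ in $F(h+g)$. It is \emph{polynomial} of degree at most $d$ if these maps are injective and their cokernels form a polynomial system of degree at most $d-1$, the zero system having degree $-1$. Replacing cokernels by cones gives the notion of a polynomial \emph{complex}. We write $\Pol_d^+$ for the $\infty$-category of cohomologically bounded below polynomial complexes of degree at most $d$. It contains the polynomial covariant systems, together with all their $\Ext$-groups.

\paragraph*{Embedding calculus.}
The manifold calculus of Weiss \cite{Wei} has its own notion of polynomiality. It concerns functors on a category $\cS$ of surfaces which may be disconnected and have many boundary components, with \emph{spaces} of embeddings as morphisms. Such a functor is \emph{$d$-excisive} if attaching any $d+1$ handles of index $0$ or $1$ yields a cocartesian cube. We write $\Exc_d^+$ for the $\infty$-category of those with values in bounded below complexes. They are determined by their restrictions to the subcategory $\cD_d\subset\cS$ of disjoint unions of a collar and at most $d$ discs, whose mapping spaces are given by the framed little $2$-discs operad.

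\paragraph*{The classification.}
The definition of a polynomial system mentions neither discs nor tangent bundles, and it involves only discrete groups. Nevertheless, the two theories coincide.

\begin{athm}[Theorem~\ref{thm:main}, Proposition~\ref{prop:saturation}]\label{thmA}
For each $d\geq0$, the restriction functors
$$\Pol_d^+\longleftarrow\Exc_d^+\longrightarrow\Fct^+(\cD_d)$$
are equivalences. In particular, each polynomial covariant system $F$ of degree at most $d$ has a unique $d$-excisive extension to all surfaces. Equivalently, it has the form
$$F(g)\simeq C_*\big(\Conf^{\mathrm{fr}}_\bullet(\Sigma_{g,1})\big)\otimes_{\cD_d}M$$
for a unique complex of $\cD_d$-modules $M$, where $\Conf^{\mathrm{fr}}_\bullet$ denotes the framed configuration spaces. The same holds modulo torsion functors for the weakly polynomial systems, and thus for all the finite degree systems of \cite{RWW}.
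\end{athm}

No finiteness assumption is made on the modules $F(g)$. It also follows that the tower of homological embedding calculus gives the \emph{universal} polynomial approximations of the permutation representations $R[\Gamma_{g,1}/\Gamma_{g-a,1}]$; see Corollary~\ref{coro:universal}.

\paragraph*{Homological representations.}
Palmer and Souli\'e \cite{PS} prove that many representations defined by the homology of configuration spaces are polynomial. Theorem~\ref{thmA} yields a converse. Let $\Mor_j(g)$ be Moriyama's representation \cite{Moy}, that is the $j$-th homology of $(\Sigma_{g,1})^j$ relative to the diagonals and the basepoint.

\begin{athm}[Theorem~\ref{thm:Moriyama}]\label{thmB}
Each polynomial covariant system $F$ of degree at most $d$ has a filtration $0=F_{-1}\subset F_0\subset\cdots\subset F_d=F$ with injections
$$F_j/F_{j-1}\hookrightarrow\Mor_j\otimes_{R[\mathfrak S_j]}L_j,$$
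where $L_j$ is an $R[\mathfrak S_j]$-module and the cokernel is weakly polynomial of degree less than $j$. In particular, the Torelli groups act unipotently on $F$.
\end{athm}

For irreducible complex representations, the effect of a polynomial dimension bound on the Torelli action is studied in \cite{Dim}.

\paragraph*{Extensions.}
Theorem~\ref{thmA} turns the homological algebra of coefficient systems into computations with finitely many discs. The basic case has a closed answer. We write $\mathbf m=\{1,\dots,m\}$.

\begin{athm}[Theorem~\ref{thm:Ext}]\label{thmC}
The $R$-module $\Ext^*_{\U\cM_2}(H^{\otimes m},H^{\otimes n})$ is free. It has a basis indexed by the partitions of $\mathbf m\sqcup\mathbf n$ in which each block meets $\mathbf m$, and each block of size $j$ carries a weight $i\geq0$ with $i+j\geq2$. The degree of a basis element is the sum of the numbers $2i+j-2$ over its blocks.
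\end{athm}

For $n=0$, these are the weighted partitions which index the twisted Mumford-Morita-Miller classes in \cite{Kaw}. The system $\tilde H$ represents the basis element of $\Ext^1(H,R)$.

\paragraph*{Stable cohomology over the localisation.}
By Madsen and Weiss \cite{MW}, the stable rational cohomology of $\Gamma_{g,1}$ is $\Sym_\bQ(\cE)=\bQ[e_1,e_2,\dots]$. Kawazumi and Souli\'e show that $H^*_\st(\Lambda^d\tilde H_\bQ)$ is usually not free over this ring, but becomes free over $\Sym_\bQ(\cE^\pm)=\bQ[e_1^{\pm1},e_2^{\pm1},\dots]$. They ask in \cite[\S3.2]{KS} whether some coefficient system has a non-free localised stable cohomology. (The question is worded for contravariant systems. Since duals of covariant systems have free stable cohomology by \cite[Th.~C]{Sou1}, we read it in the ``exotic'' framework \cite[\S1.3.2]{KS} of the systems $\Lambda^d\tilde H_\bQ$.) One of the extensions in Theorem~\ref{thmC} provides such a system.

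\begin{athm}[Theorem~\ref{thm:nonfree}]\label{thmD}
There is an extension $0\to H_\bQ\to F\to H_\bQ^{\otimes2}\to0$ of covariant systems in that framework such that $H^{\mathrm{odd}}_\st(F)\cong\bQ[t]$, where $e_i$ acts by $t^i$. In particular, $\Sym_\bQ(\cE^\pm)\otimes_{\Sym_\bQ(\cE)}H^*_\st(F)$ is not free.
\end{athm}

\paragraph*{Method and earlier work.}
The closest analogue of Theorem~\ref{thmA} is Arone's identification \cite{Aro} of polynomial functors on free groups with excisive functors on spaces. Likewise, Theorem~\ref{thmC} is the analogue for surfaces of Vespa's computation \cite{Ves} for free groups. Weak polynomiality is due to Djament and Vespa \cite{DV}, who describe the polynomial functors on hermitian spaces modulo those of lower degree. Krannich and Kupers \cite{KK} relate embedding calculus for surfaces to Moriyama's representations.

We extend a polynomial system to all surfaces by a right Kan extension. By hypothesis, this extension is polynomial with respect to adding \emph{tori}, and the main point is to prove that it is so with respect to single \emph{handles}. For this we run Quillen's stability argument on its cross effects. The geometric inputs come from Harr, Vistrup and Wahl \cite{HVW}: the connectivity of the disordered arc complex, and the Dehn twists which relate its faces. The principle that stabilising the genus forces invariance under other handles is that of Galatius and Randal-Williams \cite{GRW}, who work with constant coefficients.

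\paragraph*{Perspectives.}
We do not determine which $\Sym_\bQ(\cE)$-modules arise as stable cohomology groups of covariant systems. It would also be interesting to know whether Theorem~\ref{thmA} holds for the manifolds $\sharp^g(S^n\times S^n)$ with a disc removed.

\paragraph*{Outline.}
In \S\ref{s:background}, we set up the two notions of polynomiality. We prove Theorem~\ref{thmA} in \S\ref{s:general} and deduce Theorems~\ref{thmB} and \ref{thmC} in \S\ref{s:computations}. The proof of Theorem~\ref{thmD} in \S\ref{s:localisation} may be read independently.

\paragraph*{Conventions and notations.}
Chains and homology have coefficients in $R$, and $H_q=H^{-q}$ for a complex. For an $\infty$-category $\cC$, we write $\Fct(\cC)$ for the functors from $\cC$ to the derived $\infty$-category of $R$. A superscript $+$ means that each value has $H^q=0$ for $q\ll0$. If $\cC$ is an ordinary category, $\Fct(\cC)$ is the derived category of functors to $R$-modules. Limits, colimits, Kan extensions and tensor products of complexes are derived.

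We will use the skeleton filtration of a cube in the following form.
\begin{itemize}
\item[$(\ast)$] Let $X$ be a cube indexed by the subsets of $K=K_1\sqcup\dots\sqcup K_n$. The total cofibre of the $n$-cube $T\mapsto X(\bigcup_{i\in T}K_i)$ has a finite filtration. Its $j$-th quotient is the direct sum, over the $j$-element subsets $J\subset K$ meeting every $K_i$, of the total cofibres of $X$ restricted to the subsets of $J$.
\end{itemize}

\tableofcontents

\section{Background and recollections}\label{s:background}

We introduce the categories of surfaces in \S\ref{ss:surfaces}, and the polynomial and excisive functors in \S\ref{ss:systems} and \S\ref{ss:excisive}. We recall the arc complex that we need in \S\ref{ss:arcs}.

\subsection{Categories of surfaces}\label{ss:surfaces}

By a \emph{surface} we mean a compact oriented smooth surface $W$, possibly disconnected but without closed components, with a parametrised interval $I\subset\partial W$ compatible with the orientation. We call $\partial W\setminus I$ the \emph{free boundary}, the component containing $I$ the \emph{main component}, and the midpoint $*$ of $I$ the basepoint.

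Let $\Emb(W,W')$ be the space of orientation-preserving embeddings which are the identity on $I$ and \emph{injective on $H_1(-;\bZ)$}. These spaces define an $\infty$-category $\cS$, in which isotopy equivalences are invertible. We smooth corners, and push the free boundary of $W$ into the interior of $W'$, without further mention.

An embedding $W\hookrightarrow\Sigma_{g,1}$ is injective on $H_1$ if and only if its complement $C$ is connected. Indeed, the kernel is $H_2(\Sigma_{g,1},W;\bZ)$, which is free on the components of $C$ missing the free boundary of $\Sigma_{g,1}$. In that case, the Euler characteristic shows that $C$ has genus $g-c$, where $c$ depends only on $W$.

Gluing the intervals of two surfaces to the free boundary of a disc defines the boundary connected sum $\natural\colon\cS\times\cS\to\cS$, with unit $\bD:=\Sigma_{0,1}$. By isotopy extension and the contractibility of the components of diffeomorphism groups \cite{Gra}, we have
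$$\Emb(\Sigma_{a,1},\Sigma_{g,1})\simeq\Gamma_{g,1}/\Gamma_{g-a,1}$$
for $a\leq g$, and this space is empty otherwise. Hence the full subcategory of $\cS$ on the surfaces $\Sigma_{g,1}$ is the ordinary category $\U\cM_2$. We abbreviate it to $\U$, and write $F(g)$ for $F(\Sigma_{g,1})$.

For a finite set $S$, let $D_S:=\bD\sqcup(S\times D^2)$ and $S_+:=S\sqcup\{*\}$. Let $\cD_d\subset\cS$ be the full subcategory on the $D_S$ with $|S|\leq d$. The space $\Emb(D_S,W)$ is naturally equivalent to the space $\Conf_S^{\mathrm{fr}}(W)$ of configurations of $S$ in the interior of $W$, with an oriented frame at each point.

\subsection{Twisted coefficient systems}\label{ss:systems}

For $F\in\Fct(\U)$, let $\tau_kF:=F(\Sigma_{k,1}\natural-)$ and let $\delta F$ be the cofibre of the natural map $F\to\tau_1F$.

\begin{defn}
A functor $F\in\Fct(\U)$ is a \emph{polynomial complex} of degree at most $d$ if $\delta^{d+1}F\simeq0$. These form the full subcategory $\Pol_d\subset\Fct(\U)$.
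\end{defn}

A polynomial covariant system is a polynomial complex concentrated in degree $0$. The complex $\delta^nF(g)$ is the total cofibre of $F$ on the cube obtained by attaching $n$ one-holed tori to $\Sigma_{g,1}$ along disjoint intervals of the free boundary. That boundary is an arc, so the cube does not depend on the intervals, up to isomorphism. (The two sign conventions for the braiding in the algebraic definition of $\U\cM_2$ also give isomorphic cubes, via half twists.)

It follows that $\tau_k$ preserves $\Pol_d$. Moreover, for $F\in\Pol_d$, the cofibre of $F\to\tau_kF$ lies in $\Pol_{d-1}$, being an iterated extension of the $\tau_j\delta F$. Finally, $(\ast)$ shows that $F(g)$ is filtered by sums of the $\delta^jF(0)$ with $j\leq d$. So an object of $\Pol_d^+$ is bounded below \emph{uniformly} in $g$.

The functor $\tau_k$ has the exact left adjoint
\begin{equation}\label{eq:Ind}
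(\Ind_kX)(g)=R[\Gamma_{g,1}]\otimes_{R[\Gamma_{g-k,1}]}X(g-k),
\end{equation}
which is zero for $g<k$. Indeed, the category of embeddings $\Sigma_{k,1}\natural\Sigma_{a,1}\to\Sigma_{g,1}$, with $a$ varying, has one component for each isotopy class of embeddings of $\Sigma_{k,1}$, and the complement is terminal in that component.

A covariant system $X$ is \emph{torsion} if $\colim_gX(g)=0$, and a complex is torsion if its homology is. Since the kernel of $X\to\tau_1X$ is always torsion, $\delta$ commutes with homology modulo torsion. A covariant system $F$ is \emph{weakly polynomial} of degree at most $d$ if $\delta^{d+1}F$ is torsion. This is the notion of \cite{DV,Sou2}, and it includes the finite degree systems of \cite[Def.~4.10]{RWW}. The homology of an object of $\Pol_d$ is weakly polynomial of degree at most $d$.

\subsection{Excisive functors}\label{ss:excisive}

A \emph{handle} for $W$ is either a disjoint \emph{disc}, or a \emph{band} attached compatibly with the orientation along two intervals of the free boundary, called its \emph{feet}. Let $h_1,\dots,h_n$ be handles with disjoint feet, and write $h_T=\bigcup_{i\in T}h_i$. For $G\in\Fct(\cS)$, the \emph{cross effect} $\cro_G(W;h_1,\dots,h_n)$ is the total cofibre of the cube $T\mapsto G(W\cup h_T)$.

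\begin{defn}
A functor $G\in\Fct(\cS)$ is \emph{$d$-excisive} if all its cross effects with $d+1$ handles vanish. These functors form the full subcategory $\Exc_d\subset\Fct(\cS)$.
\end{defn}

The cross effects with more handles then vanish too, and $\Exc_{-1}=0$. Let $E(W):=C_*\Emb(-,W)\in\Fct(\cD_d^{\mathrm{op}})$. The following is the basic result of manifold calculus \cite{Wei,BW}. We include the proof for our variant.

\begin{prop}\label{prop:Weiss}
Restriction is an equivalence $\Exc_d\to\Fct(\cD_d)$, whose inverse is the left Kan extension $M\mapsto E(-)\otimes_{\cD_d}M$. For $G\in\Exc_d$, each $G(W)$ is obtained by finite colimits from the values of $G$ on $\cD_d$. In particular, $\Exc_d^+\simeq\Fct^+(\cD_d)$.
\end{prop}

\begin{proof}
Let $W'=W\cup h_0\cup\dots\cup h_d$. Let $A_i$ be the cocore of $h_i$ if it is a band, and $h_i$ itself if it is a disc. Then $W\cup h_T$ is isotopy equivalent to $W'\setminus\bigcup_{i\notin T}A_i$. If $|S|\leq d$, each configuration of $S$ misses some $A_i$, so the open sets $\Conf_S^{\mathrm{fr}}(W'\setminus A_i)$ cover $\Conf^{\mathrm{fr}}_S(W')$. By Mayer-Vietoris, $C_*\Emb(D_S,-)$ is $d$-excisive. Hence so is every left Kan extension from $\cD_d$.

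For the second assertion, write $W$ as some $D_S$ with $b$ bands attached. If $b=0$ and $|S|>d$, we use $d+1$ of the discs as handles and induct on $|S|$. If $b>0$, we subdivide one band into $d+1$ bands separated by $d$ discs. All the non-terminal vertices of the resulting cube can be built with $b-1$ bands, and we induct on $b$. Thus a $d$-excisive functor which vanishes on $\cD_d$ is zero. Applying this to the cofibre of the counit $E(-)\otimes_{\cD_d}G\to G$ ends the proof.
\end{proof}

\subsection{The disordered arc complex}\label{ss:arcs}

Let $C$ be a connected oriented surface with two distinct points $b_0,b_1\in\partial C$. A $p$-simplex of the \emph{disordered arc complex} is a collection of $p+1$ isotopy classes of arcs from $b_0$ to $b_1$ which are disjoint away from their endpoints, have connected complement, and have the same anticlockwise order at $b_0$ and at $b_1$.

\begin{thm}[{\cite[Th.~C]{HVW}}]\label{thm:HVW}
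If $C$ has genus $\gamma$, this complex is at least $\frac{2\gamma-4}{3}$-connected, whether or not $b_0$ and $b_1$ lie on the same boundary component.
\end{thm}

Let $V$ be a surface with two disjoint intervals $J_0,J_1$ in its free boundary. For $p\geq-1$, let $V_p$ be obtained from $V$ by attaching $p+1$ bands from $J_0$ to $J_1$, in the same order along $J_0$ and $J_1$ for the boundary orientation. The possible positions of the feet form a contractible space. So the embeddings $d^i\colon V_{p-1}\to V_p$ which miss the $i$-th band define an augmented semi-cosimplicial object $V=V_{-1}\to V_\bullet$ of $\cS$.

\begin{lem}[compare \cite{HVW}]\label{lem:twist}
For $0\leq i<p$, the embedding $d^i$ is isotopic to the composite of $d^{i+1}$ with a power of a Dehn twist of $V_p$. The twist and the isotopy are supported near $J_0$, $J_1$ and the bands.
\end{lem}

\begin{proof}
Take the bands $i$ and $i+1$, together with collars of the two subintervals spanned by their feet. Their union is an annulus. By the order condition, it meets the rest of $V_p$ along one arc on each of its boundary circles. The embeddings $d^i$ and $d^{i+1}$ agree outside this annulus, and inside it they are two strips joining these arcs. Any two such strips differ by a power of the twist along the core.
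\end{proof}

\section{Extension to all surfaces: general theory}\label{s:general}

In this section, we prove Theorem~\ref{thmA}. We show in \S\ref{ss:restriction} that restriction to $\U$ detects excisive functors. We study its right adjoint in \S\ref{ss:tools} and prove in \S\ref{ss:proof} that it takes polynomial complexes to excisive functors. We treat weakly polynomial systems in \S\ref{ss:weak}.

\subsection{Restriction of excisive functors}\label{ss:restriction}

For $G\in\Exc_d$, let $\partial_dG$ be the total cofibre of the $d$-cube $T\mapsto G(D_T)$, where $T\subset\mathbf d$.

\begin{prop}\label{prop:restriction}
Let $G\in\Exc_d$.
\begin{enumerate}
\item[(1)] If exactly $b$ of the handles $h_1,\dots,h_d$ are bands, then $\cro_G(W;h_1,\dots,h_d)\simeq\partial_dG[b]$.
\item[(2)] The restriction $F=G|_\U$ lies in $\Pol_d$, and $\delta^dF(0)\simeq\partial_dG[d]^{\oplus2^d}$.
\item[(3)] If $G|_\U\simeq0$, then $G\simeq0$.
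\end{enumerate}
\end{prop}

\begin{proof}
As $G$ is $d$-excisive, the cross effect in (1) does not change when we attach to $W$ a further handle, away from the given feet. Now $W$ is built in this way from the disjoint union of $\bD$ and small discs around the $2b$ feet. So we may assume that $W$ is this union. Let $h$ be one of the bands, joining the discs $A$ and $B$. The composite
$$A\subset A\sqcup B\subset A\cup h\cup B$$
is an isotopy equivalence. Hence the cofibre for attaching $h$ is the suspension of the cofibre for adding $B$, naturally in the other handles. Doing this for each band, and then removing the discs $A$, proves (1).

Attaching a torus amounts to attaching two bands. By $(\ast)$, the complex $\delta^nF(g)$ is thus filtered by the cross effects for those sets of bands which contain at least one band of each torus. For $n=d+1$ they all vanish. For $n=d$ only the quotient with $d$ bands survives, and it has $2^d$ summands. With (1), this proves (2).

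If $G|_\U\simeq0$, then $\partial_dG\simeq0$ by (2), so $G$ is $(d-1)$-excisive by (1). Then (3) follows by induction.
\end{proof}

\subsection{Key tools to study the right Kan extension}\label{ss:tools}

For $W\in\cS$, let $Y_W:=C_*\Emb(W,-)\in\Fct(\U)$. The right Kan extension of $F\in\Fct(\U)$ to $\cS$ is
$$\widehat F(W)=\RHom_\U(Y_W,F).$$
Since $\U$ is a full subcategory, $\widehat F|_\U\simeq F$. If $H^qF=0$ for all $q<q_0$, the same holds for $\widehat F$.

\begin{lem}\label{lem:translation}
There is a natural cofibre sequence $\widehat F(W)\to\widehat F(\Sigma_{1,1}\natural W)\to\widehat{\delta F}(W)$.
\end{lem}

\begin{proof}
The functor $\natural$ induces a map $\Ind_kY_W\to Y_{\Sigma_{k,1}\natural W}$. The restriction map
$$\Emb(\Sigma_{k,1}\natural W,\Sigma_{g,1})\longrightarrow\Emb(\Sigma_{k,1},\Sigma_{g,1})\simeq\Gamma_{g,1}/\Gamma_{g-k,1}$$
has homotopy fibre $\Emb(W,\Sigma_{g-k,1})$, so the first map is an equivalence by \eqref{eq:Ind}. By adjunction, $\widehat F(\Sigma_{k,1}\natural W)\simeq\widehat{\tau_kF}(W)$, naturally in $W$ and in $\Sigma_{k,1}\in\U$. We apply this to the morphism $\bD\to\Sigma_{1,1}$.
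\end{proof}

\begin{lem}\label{lem:orthogonal}
Let $X\in\Fct(\U)$ satisfy $H_iX=0$ for $i<0$. Assume that, for each $i$, we have $H_iX(g)=0$ for $g$ large. Then $\RHom_\U(X,F)\simeq0$ for all $F\in\Pol_d^+$.
\end{lem}

\begin{proof}
As $F$ is uniformly bounded below, each $\Ext^n(X,F)$ depends only on a Postnikov truncation of $X$. So we may assume that $\tau_kX\simeq0$ for some $k$. For a map $f\colon X\to F[n]$, the composite $X\to F[n]\to\tau_kF[n]$ factors through $\tau_kX$, and thus vanishes. Hence $f$ lifts to the fibre of $F[n]\to\tau_kF[n]$. This fibre lies in $\Pol^+_{d-1}$, so $f=0$ by induction on $d$.
\end{proof}

\begin{lem}\label{lem:descent}
For $F\in\Pol_d^+$ and $(V,J_0,J_1)$ as in \S\ref{ss:arcs}, the map $\widehat F(V)\to\mathrm{Tot}\,\widehat F(V_\bullet)$ is an equivalence.
\end{lem}

\begin{proof}
Fix a point of $\Emb(V,\Sigma_{g,1})$, with connected complement $C$. The homotopy fibre of $\Emb(V_p,\Sigma_{g,1})\to\Emb(V,\Sigma_{g,1})$ over it is the space of systems of $p+1$ disjoint bands in $C$ with the prescribed feet and with connected complement. Its components are contractible by \cite{Gra}, and they are the $p$-simplices of the disordered arc complex of $C$. This complex is therefore the homotopy fibre of
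$$|\Emb(V_\bullet,\Sigma_{g,1})|\longrightarrow\Emb(V,\Sigma_{g,1}).$$
The genus of $C$ is $g-c$ with $c$ independent of the embedding. So, by Theorem~\ref{thm:HVW}, the cofibre of $|Y_{V_\bullet}|\to Y_V$ satisfies the hypotheses of Lemma~\ref{lem:orthogonal}. We conclude by applying $\RHom_\U(-,F)$.
\end{proof}

\subsection{Proof of the classification}\label{ss:proof}

\begin{thm}\label{thm:excisive}
If $F\in\Pol_d^+$, then $\widehat F\in\Exc_d^+$.
\end{thm}

\begin{proof}
We proceed by induction on $d$, the case $d=-1$ being trivial. Fix abstract handles $h_1,\dots,h_d$. Throughout the proof, $V$ ranges over all the surfaces equipped with feet for these handles, and all further handles are attached away from these feet. We set
$$Z(V):=\cro_{\widehat F}(V;h_1,\dots,h_d).$$
This is functorial for handle attachments and for diffeomorphisms fixing the boundary. Embeddings which are isotopic relative to $I$ and the feet induce the same map on $H^*Z$. The complexes $Z(V)$ are bounded below uniformly in $V$. We have to show that $Z(V)\to Z(V\cup h)$ is an equivalence for every handle $h$.

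\smallskip
\underline{Step 1: tori.} By Lemma~\ref{lem:translation}, the cofibre of $Z(V)\to Z(\Sigma_{1,1}\natural V)$ is $\cro_{\widehat{\delta F}}(V;h_1,\dots,h_d)$. This vanishes by induction, since $\delta F\in\Pol^+_{d-1}$. So that map is an equivalence.

\smallskip
\underline{Step 2: diffeomorphisms.} Let $\Gamma$ be the mapping class group of the main component of $\Sigma_{2,1}\natural V$, relative to its whole boundary. It acts on $H^*Z(\Sigma_{2,1}\natural V)$. The twist along a non-separating curve of $\Sigma_{2,1}$ fixes the inclusion of $V$, so it acts trivially by Step~1. In genus at least $2$, the group $\Gamma$ is generated by twists along non-separating curves \cite[Cor.~4.16]{FM}, and these are all conjugate. Hence $\Gamma$ acts trivially. By Step~1 again, any Dehn twist in the main component of $V$ acts trivially on $H^*Z(V)$.

\smallskip
\underline{Step 3: bands with a foot on the main component.} We prove by induction on $q$ that all such bands, for all $V$, induce isomorphisms on $H^qZ$. This holds for $q\ll0$, since the groups vanish.

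Let $J_0,J_1$ be the feet of the band, so that $V\cup h\cong V_0$. We apply Lemma~\ref{lem:descent} to each $V\cup h_T$ with $T\subset\mathbf d$ and take total cofibres, which gives $Z(V)\simeq\mathrm{Tot}\,Z(V_\bullet)$. By the uniform lower bound, we get a spectral sequence
$$E_1^{p,q}=H^qZ(V_p)\ \Longrightarrow\ 0\qquad(p\geq-1),$$
with differentials $d_r\colon E_r^{p,q}\to E_r^{p+r,q-r+1}$. By Lemma~\ref{lem:twist} and Step~2, the $p+1$ cofaces $V_{p-1}\to V_p$ induce the same map $u_p$ on cohomology. So the $q$-th row of the first page is
$$H^qZ(V)\xrightarrow{\,u_0\,}H^qZ(V_0)\xrightarrow{\ 0\ }H^qZ(V_1)\xrightarrow{\,u_2\,}H^qZ(V_2)\xrightarrow{\ 0\ }\cdots.$$
Each $u_p$ is induced by attaching a band with a foot on the main component. By the inductive assumption, the rows below the $q$-th one are therefore exact. So no differential $d_r$ with $r\geq2$ leaves $E_2^{-1,q}=\mathrm{Ker}(u_0)$ or $E_2^{0,q}=\mathrm{Coker}(u_0)$. None arrives there either, as there are no columns with $p<-1$. The abutment being zero, $u_0$ is an isomorphism.

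\smallskip
\underline{Step 4: the other handles.} Let $h$ be a band with no foot on the main component. Choose a band $h'$ joining the main component to a component which carries a foot of $h$. By Step~3, the inclusions
$$V\subset V\cup h',\qquad V\cup h'\subset V\cup h'\cup h,\qquad V\cup h\subset V\cup h\cup h'$$
induce equivalences on $Z$. Hence so does $V\subset V\cup h$. If $h$ is a disc, we join it to the main component by a band $h'$. Then $V\subset V\cup h\cup h'$ is an isotopy equivalence, and we apply Step~3 to $h'$.
\end{proof}

\begin{thm}\label{thm:main}
The restriction functors $\Exc_d^+\to\Pol_d^+$ and $\Exc_d^+\to\Fct^+(\cD_d)$ are equivalences. For $G\in\Exc_d^+$ and any surface $W$, we have
\begin{equation}\label{eq:Yoneda}
G(W)\simeq\RHom_\U(Y_W,G|_\U).
\end{equation}
\end{thm}

\begin{proof}
The second equivalence is Proposition~\ref{prop:Weiss}. By Proposition~\ref{prop:restriction}(2) and Theorem~\ref{thm:excisive}, restriction and right Kan extension form an adjunction between $\Exc_d^+$ and $\Pol_d^+$. Its counit is an equivalence. The cofibre of the unit $G\to\widehat{G|_\U}$ is $d$-excisive and vanishes on $\U$, so it is zero by Proposition~\ref{prop:restriction}(3). This also gives \eqref{eq:Yoneda}.
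\end{proof}

\subsection{Weakly polynomial systems}\label{ss:weak}

The torsion systems form a localising subcategory of the Grothendieck category of covariant systems. Let $\mathsf q$ be the quotient functor and $\mathsf s$ its right adjoint. We set $F^\sat:=\mathrm R\mathsf s(\mathsf qF)\in\Fct^+(\U)$. As for any such quotient, $\mathrm R\mathsf s$ is fully faithful, the map $F\to F^\sat$ has torsion cofibre, and $F^\sat$ is right orthogonal to the torsion complexes.

\begin{prop}\label{prop:saturation}
If $F$ is weakly polynomial of degree at most $d$, then $F^\sat\in\Pol^+_d$. Hence the category of these systems modulo torsion embeds fully faithfully in $\Fct^+(\cD_d)$.
\end{prop}

\begin{proof}
A torsion system is a union of subsystems which vanish in large genus. So \eqref{eq:Ind} shows that $\Ind_1$ preserves torsion. Therefore $\tau_1$ and $\delta$ preserve the right orthogonal of the torsion complexes. They also preserve torsion. Thus $\delta^{d+1}F^\sat$ is both torsion and right orthogonal to the torsion complexes, so it is zero.
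\end{proof}

\section{Polynomial systems: structure and computations}\label{s:computations}

We now apply Theorem~\ref{thm:main}. We prove Theorem~\ref{thmB} in \S\ref{ss:Moriyama}, derive two formal consequences in \S\ref{ss:universal} and prove Theorem~\ref{thmC} in \S\ref{ss:Ext}.

\subsection{A filtration by homological representations}\label{ss:Moriyama}

For a based space $W$, let $B_d(W)\subset W^d$ consist of the tuples with two equal entries or with an entry equal to $*$. The pair $(W^d,B_d(W))$ is an $\mathfrak S_d$-equivariant homotopy functor of $W$. If $W$ is a wedge of circles, $W^d\setminus B_d(W)$ is a disjoint union of open $d$-cells, permuted freely by $\mathfrak S_d$. So for $W=\Sigma_{g,1}$ the homology of the pair is concentrated in degree $d$, where it is a free $R[\mathfrak S_d]$-module. This is the representation $\Mor_d(g)$ of \cite{Moy}.

\begin{thm}\label{thm:Moriyama}
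Let $F$ be weakly polynomial of degree at most $d$. There exist an $R[\mathfrak S_d]$-module $L$ and a natural map $F\to\Mor_d\otimes_{R[\mathfrak S_d]}L$ whose kernel and cokernel are weakly polynomial of degree at most $d-1$.
\end{thm}

\begin{proof}
Let $G\in\Exc_d^+$ extend $F^\sat$. Let $G'\in\Exc_{d-1}$ be the left Kan extension of $G|_{\cD_{d-1}}$, and let $\bar G$ be the cofibre of $G'\to G$. Then $\bar G$ vanishes on $\cD_{d-1}$ and $\bar G(D_{\mathbf d})\simeq\partial_dG$.

The complex $\delta^dF^\sat$ is constant. It agrees modulo torsion with $\delta^dF$, whose homology is torsion outside degree $0$. So it is concentrated in degree $0$. By Proposition~\ref{prop:restriction}(2), $\partial_dG[d]$ is thus an ordinary module $L$.

Hence $\bar G[d]|_{\cD_d}$ takes values in $R$-modules, and factors through the homotopy category of $\cD_d$. An endomorphism of $D_{\mathbf d}$ either misses a disc, and then factors through $\cD_{d-1}$, or is isotopic to a permutation of the discs. So $\bar G|_{\cD_d}$ is determined by the $\mathfrak S_d$-action on $L$.

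Now consider the functor
$$Q(W):=C_*(W^d,B_d(W))\otimes_{R[\mathfrak S_d]}L[-d].$$
It is $d$-excisive by the covering argument of Proposition~\ref{prop:Weiss}. As $D_S\simeq S_+$, it vanishes on $\cD_{d-1}$ and takes the value $L[-d]$ on $D_{\mathbf d}$, with the same $\mathfrak S_d$-action. Therefore $\bar G\simeq Q$ by Proposition~\ref{prop:Weiss}. We obtain a map
$$F\longrightarrow F^\sat\longrightarrow Q|_\U=\Mor_d\otimes_{R[\mathfrak S_d]}L.$$
Its fibre agrees modulo torsion with $G'|_\U\in\Pol_{d-1}$, whence the result.
\end{proof}

\paragraph*{Proof of Theorem~\ref{thmB}.}
We define the filtration by taking successive kernels in Theorem~\ref{thm:Moriyama}. The last one, $F_{-1}$, is torsion, hence zero because the maps $F(g)\to F(1+g)$ are injective. Finally, $B_j(W)$ is a finite union of subspaces whose intersections are all powers of $W$. By Mayer-Vietoris, $\Mor_j$ has a finite filtration by subquotients of sums of tensor powers of $H$. So the Torelli groups act unipotently on $\Mor_j$, on $\Mor_j\otimes_{R[\mathfrak S_j]}L_j$, and thus on $F$.\qed

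\subsection{Universal approximations and stable homology}\label{ss:universal}

The $d$-th stage of homological embedding calculus is the natural map
$$C_*\Emb(W,W')\longrightarrow T_d(W,W'):=\RHom_{\cD_d^{\mathrm{op}}}(E(W),E(W')).$$
Its target is $d$-excisive in $W'$. It is bounded, because the induction in Proposition~\ref{prop:Weiss} builds $E(W)$ from finitely many representable functors.

\begin{coro}\label{coro:universal}
For each surface $W$, the map $Y_W\to T_d(W,-)|_\U$ is initial among the maps from $Y_W$ to an object of $\Pol_d^+$.
\end{coro}

\begin{proof}
For $F\in\Pol_d^+$, consider the map $\RHom_\U(T_d(W,-),F)\to\RHom_\U(Y_W,F)$. The source is $d$-excisive in $W$ because $E$ is, and the target is so by Theorem~\ref{thm:excisive}. The map is an equivalence for $W\in\cD_d$ by the Yoneda lemma, and hence for all $W$.
\end{proof}

\begin{coro}\label{coro:homology}
If $F\in\Pol_d^+$ corresponds to $M\in\Fct^+(\cD_d)$, then $H_*(\U;F)\cong H_*(\cD_d;M)$. If moreover $R$ is a field and $F$ is a covariant system, then
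$$\colim_gH_*(\Gamma_{g,1};F(g))\cong H_*(\Gamma_{\infty,1};R)\otimes H_*(\cD_d;M).$$
\end{coro}

\begin{proof}
Let $G$ be the excisive extension. Since it is left Kan extended from $\cD_d$, we have $\colim_{\cD_d}M\simeq\colim_\cS G$. Constant functors are excisive, so by Theorem~\ref{thm:main} the map $\colim_\U F\to\colim_\cS G$ becomes an equivalence after applying $\RHom(-,A)$, for any module $A$. Taking for $A$ an injective cogenerator proves the first claim. The second is then Souli\'e's decomposition \cite[Th.~C]{Sou1}, which is the same formula with $H_*(\U;F)$ as last factor.
\end{proof}

\subsection{$\Ext$-group computations}\label{ss:Ext}

Let $P_m(W):=C_*(W^m)$, which is $m$-excisive by the covering argument of Proposition~\ref{prop:Weiss}. Consider a partition $S$ of $\mathbf m$, viewed as its set of blocks, a function $w\colon S\to\bN$ and a map $f\colon\mathbf n\to S_+$. We define $\phi_{S,w,f}$ as the composite of three natural maps of chain complexes:
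\begin{itemize}
\item the Gysin map $C_*(W^m)\to C_*(W^S)[2(m-|S|)]$ of the diagonal $W^S\subset W^m$;
\item the cap product with $\prod_{s\in S}\bar e_s^{\,w(s)}$, where $\bar e_s$ is the Euler class of the tangent bundle of the factor $s$;
\item the map induced by $W^S\to W^n$, $(x_s)\mapsto(x_{f(1)},\dots,x_{f(n)})$, where $x_*=*$.
\end{itemize}
The first two are natural for embeddings because the oriented tangent bundle is. The class $\phi_{S,w,f}\in\Ext_\U^*(P_m,P_n)$ has degree $2(m-|S|)+2\sum_sw(s)$. We call $(S,w,f)$ \emph{reduced} if $f$ misses $*$ and each singleton block of weight $0$ lies in the image of $f$. On $\U$, the basepoint splits $P_1$ as $R\oplus H[1]$, so $H[1]^{\otimes m}$ is a summand of $P_m$.

\begin{thm}\label{thm:Ext}
The classes $\phi_{S,w,f}$ form a basis of $\Ext_\U^*(P_m,P_n)$. The reduced ones project to a basis of $\Ext^*_\U(H[1]^{\otimes m},H[1]^{\otimes n})$.
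\end{thm}

\begin{proof}
The functor $C_*\Conf_S$ is the homotopy quotient of $Y_{D_S}$ by $SO(2)^S$. The equivalence $D_S\to S_+$ is equivariant for the trivial action on the target. So \eqref{eq:Yoneda} gives
\begin{equation}\label{eq:ExtConf}
\Ext_\U^*(C_*\Conf_S,P_n)\cong H^*\big(P_n(D_S)^{hSO(2)^S}\big)\cong R[(S_+)^n]\otimes R[\bar e_s;s\in S].
\end{equation}

Working in the interior of $W$, let $O_r\subset W^m$ be the open set of tuples with at least $r$ distinct entries. Then $O_r\setminus O_{r+1}$ is the disjoint union of the $\Conf_S(W)$ over the partitions $S$ with $r$ blocks. Their normal bundles are sums of $m-r$ tangent bundles. The Thom isomorphism thus gives
$$C_*(O_r,O_{r+1})\simeq\bigoplus_{|S|=r}C_*\Conf_S(W)[2(m-r)],$$
naturally in $W$. By \eqref{eq:ExtConf}, the spectral sequence of this filtration for $\Ext^*_\U(P_m,P_n)$ is concentrated in even total degrees, so it degenerates. If $|S|=r$, the map $\phi_{S,w,f}$ vanishes on $C_*(O_{r+1})$, and it induces on $C_*(O_r,O_{r+1})$ the basis element $f\otimes\prod_s\bar e_s^{\,w(s)}$ of the summand $S$. This proves the first claim.

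If $f$ hits $*$, one output of $\phi_{S,w,f}$ factors through $R\to P_1$. If a singleton block of weight $0$ is not hit by $f$, one input factors through $P_1\to R$. In both cases, $\phi_{S,w,f}$ projects to zero. So the reduced classes span the projective module $\Ext_\U^*(H[1]^{\otimes m},H[1]^{\otimes n})$.

Now $P_m=\bigoplus_{A\subset\mathbf m}H[1]^{\otimes A}$, and an arbitrary triple is the same thing as a reduced triple on a pair of subsets $A\subset\mathbf m$ and $B\subset\mathbf n$, with the same degree. By induction on $m+n$, the number of reduced triples in each degree is therefore the rank of that module. So they form a basis.
\end{proof}

A reduced triple is a weighted partition of $\mathbf m\sqcup\mathbf n$ as in Theorem~\ref{thmC}, with blocks $s\sqcup f^{-1}(s)$. After removing the suspensions, a block of weight $i$ with $a$ elements in $\mathbf m$ and $b$ elements in $\mathbf n$ contributes
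$$2(a-1)+2i+b-a=2i+(a+b)-2$$
to the degree. This proves Theorem~\ref{thmC}.

\begin{eg}
The Yoneda algebra $\Ext_\U^*(H,H)$ is the polynomial algebra $R[\bar e]$ on the Euler class. The module $\Ext_\U^1(H,R)$ is generated by the component $H[1]\to R[2]$ of the cap product with $\bar e$. By the Gysin sequence, this is the class of $0\to R\to\tilde H\to H\to0$, up to sign. The module $\Ext_\U^1(H^{\otimes2},H)$ has rank $3$.
\end{eg}

\section{Stable cohomology over the localisation of $\Sym_\bQ(\cE)$}\label{s:localisation}

In this section, $R=\bQ$. We construct an explicit element of $\Ext^1_\U(H^{\otimes2},H)$ and compute the odd stable cohomology of the corresponding system.

\subsection{Twisted Mumford-Morita-Miller classes}

Let $\pi\colon X\to B\Gamma_{g,1}$ be the universal surface bundle and $\bar e$ its vertical Euler class. Let $\omega\in H^1(X,\partial X;H)$ be the unique class which restricts on each fibre to the canonical isomorphism $H_1(\Sigma_{g,1},\partial\Sigma_{g,1})\cong H$. For $j\geq1$ and $i+j\geq2$, we use the tensor-valued classes
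$$m_{i,j}:=\pi_!(\bar e^{\,i}\omega^j)\in H^{2i+j-2}(\Gamma_{g,1};H^{\otimes j}),$$
and we set $m_{i+1,0}:=e_i$. By Kawazumi \cite[Th.~1.B]{Kaw}, $H^*_\st(H^{\otimes n})$ is the free $\Sym_\bQ(\cE)$-module on the products of these classes indexed by the weighted partitions of $\mathbf n$. In particular:
\begin{itemize}
\item $H^*_\st(H)$ lies in odd degrees and has basis $\{m_{i,1};i\geq1\}$;
\item $H^*_\st(H^{\otimes2})$ lies in even degrees and has basis $\{m_{i,2};i\geq0\}\sqcup\{m_{i,1}m_{j,1};i,j\geq1\}$;
\item $H^1_\st(H^{\otimes3})$ has a basis formed by $m_{0,3}$ and the three placements of $m_{1,1}m_{0,2}$.
\end{itemize}

Let $\mu$ be the intersection pairing. We need the two contraction formulas
\begin{equation}\label{eq:contraction}
(\id\otimes\mu\otimes\id)_*(m_{i,a}\,m_{k,b})=-m_{i+k,a+b-2},\qquad(\id\otimes\mu)_*(m_{i,3})=-m_{i+1,1}.
\end{equation}
In the first one, $\mu$ pairs the last factor of $m_{i,a}$ with the first factor of $m_{k,b}$; this is \cite[Th.~6.2]{KM}, recalled in \cite[\S1.3.1]{KS}. The second follows from Morita's identity $\mu_*(\omega^2)=2\nu-e-\bar e$ on the closed surface bundle; see \cite{Mor} and \cite[\S6]{KM}. Here $\nu$ is the class of the section, so that $\nu\omega=0$, and the Euler class $e$ along the section vanishes on $\Gamma_{g,1}$.

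\subsection{A quadratic system with non-free localisation}

We call a family of $1$-cocycles $c\colon\Gamma_{g,1}\to H(g)^{\otimes j}$ \emph{additive} if $c(\psi\natural\varphi)=c(\psi)+c(\varphi)$ for all $\psi\in\Gamma_{h,1}$ and $\varphi\in\Gamma_{g,1}$. The next lemma is a form of the known relation between $m_{0,3}$ and the Johnson homomorphism \cite{KM}.

\begin{lem}\label{lem:additive}
In large genus, $m_{0,3}$ and $m_{1,1}$ are represented by additive families $c_3$ and $c_1$.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the augmentation ideal of $\bQ[\pi_1\Sigma_{g,1}]$. Free generators $x$ adapted to the decomposition $\Sigma_{g,1}=\Sigma_{1,1}^{\natural g}$ define a linear section $s\colon[x]\mapsto x-1$ of $\mathfrak a/\mathfrak a^3\to H$. The cocycles
$$c(\varphi)=\varphi s\varphi^{-1}-s\in\Hom(H,H^{\otimes2})\cong H^{\otimes3}$$
are additive. Their classes are non-zero, as they restrict to the Johnson homomorphism on the Torelli group.

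Over $\Gamma_{1,1}\times\Gamma_{g-1,1}$, the class $\omega$ is the sum of the corresponding classes of the two subsurfaces, which have disjoint supports. So the classes $m_{i,j}$ are additive too. Now restrict to $\Gamma_{g-1,1}$ and project to the three summands of type $H(g-1)\otimes H(1)^{\otimes2}$. This kills $[c]$ and $m_{0,3}$, while the three placements of $m_{1,1}m_{0,2}$ remain linearly independent. Hence $[c]=\lambda m_{0,3}$ with $\lambda\neq0$, and $\lambda$ is independent of large $g$ by additivity. We set $c_3=c/\lambda$ and, using \eqref{eq:contraction}, $c_1=-(\id\otimes\mu)c_3$.
\end{proof}

Writing $c_3(\varphi)=\sum v_1\otimes v_2\otimes v_3$, we define a cocycle $\xi\colon\Gamma_{g,1}\to\Hom(H^{\otimes2},H)$ by
\begin{equation}\label{eq:xi}
\xi(\varphi)(x\otimes y):=\sum\mu(v_3,x)\,\mu(v_2,y)\,v_1+\mu(c_1(\varphi),x)\,y.
\end{equation}
Let $F(g):=H(g)\oplus H(g)^{\otimes2}$, with the action $\varphi\cdot(v,z)=(\varphi v+\xi(\varphi)(\varphi z),\varphi z)$.

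By additivity, $\xi(\psi\natural\varphi)$ agrees with $\xi(\varphi)$ on $H(g)^{\otimes2}$. So the inclusions $F(g)\to F(h+g)$ make $F$ a covariant system. It is an extension of $H^{\otimes2}$ by $H$, hence polynomial of degree $2$. Formula \eqref{eq:xi} also shows that the projections $F(1+g)\to F(g)$ are $\Gamma_{g,1}$-equivariant. These splittings place $F$ in the framework of \cite[\S1.3.2]{KS}, where $H^*_\st(F)$ is the inverse limit along the maps that they induce. By the five lemma, these maps are isomorphisms in each degree for $g$ large.

\begin{thm}\label{thm:nonfree}
There are $\Sym_\bQ(\cE)$-module isomorphisms
$$H^{\mathrm{odd}}_\st(F)\cong\big(\Sym_\bQ(\cE)/(e_{i+j}-e_ie_j;\,i,j\geq1)\big)\{m_{1,1}\}\cong\bQ[t],$$
where $e_i$ acts by $t^i$. The localisation of $H_\st^*(F)$ is not free over $\Sym_\bQ(\cE^\pm)$.
\end{thm}

\begin{proof}
For parity reasons, $H^{\mathrm{odd}}_\st(F)$ is the cokernel of the connecting homomorphism $H^*_\st(H^{\otimes2})\to H^*_\st(H)$, which is the cup product with $[\xi]$ up to sign. We apply \eqref{eq:contraction} to the two terms of \eqref{eq:xi} and obtain
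$$[\xi]\cup m_{i,2}=m_{i+1,1}-m_{i+1,1}=0,\qquad[\xi]\cup(m_{i,1}m_{j,1})=m_{i+j,1}-e_i\,m_{j,1}.$$
In the cokernel, the relations with $j=1$ say that $m_{i+1,1}=e_im_{1,1}$. The remaining ones then become $(e_{i+j-1}-e_ie_{j-1})m_{1,1}=0$ for $i\geq1$ and $j\geq2$. This proves the first claim. After localisation, this summand becomes $\bQ[t^{\pm1}]$. It is non-zero and annihilated by $e_2-e_1^2$, so it cannot lie in a free module over the domain $\Sym_\bQ(\cE^\pm)$.
\end{proof}

\begin{thebibliography}{KRW20}
\small
\bibitem[Aro25]{Aro} G.~Arone. \emph{Polynomial functors from free groups to a stable infinity-category}. arXiv:2504.04114.
\bibitem[BW13]{BW} P.~Boavida de Brito and M.~Weiss. \emph{Manifold calculus and homotopy sheaves}. Homology Homotopy Appl. 15 (2013).
\bibitem[Dim26]{Dim} \emph{Dimensions and rigidity of complex representations of mapping class groups}. Preprint, arXiv:2612.25682.
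\bibitem[DV19]{DV} A.~Djament and C.~Vespa. \emph{Foncteurs faiblement polynomiaux}. Int. Math. Res. Not. (2019).
\bibitem[FM12]{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.
\bibitem[GRW17]{GRW} S.~Galatius and O.~Randal-Williams. \emph{Homological stability for moduli spaces of high dimensional manifolds. II}. Ann. of Math. 186 (2017).
\bibitem[Gra73]{Gra} A.~Gramain. \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}. Ann. Sci. \'Ecole Norm. Sup. 6 (1973).
\bibitem[HVW24]{HVW} O.~Harr, M.~Vistrup and N.~Wahl. \emph{Disordered arcs and Harer stability}. High. Struct. 8 (2024). arXiv:2211.03858.
\bibitem[Iva93]{Iva} N.~V.~Ivanov. \emph{On the homology stability for Teichm\"uller modular groups: closed surfaces and twisted coefficients}. Contemp. Math. 150 (1993).
\bibitem[Kaw08]{Kaw} N.~Kawazumi. \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}. Adv. Stud. Pure Math. 52 (2008).
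\bibitem[KM01]{KM} N.~Kawazumi and S.~Morita. \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the Mumford-Morita-Miller classes}. Preprint, University of Tokyo, 2001.
\bibitem[KS23]{KS} N.~Kawazumi and A.~Souli\'e. \emph{Stable twisted cohomology of the mapping class groups in the exterior powers of the unit tangent bundle homology}. arXiv:2311.01791.
\bibitem[KK24]{KK} M.~Krannich and A.~Kupers. \emph{Embedding calculus for surfaces}. Algebr. Geom. Topol. 24 (2024).
\bibitem[KRW20]{KRW} A.~Kupers and O.~Randal-Williams. \emph{On the cohomology of Torelli groups}. Forum Math. Pi 8 (2020).
\bibitem[Loo96]{Loo} E.~Looijenga. \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map}. J. Algebraic Geom. 5 (1996).
\bibitem[MW07]{MW} I.~Madsen and M.~Weiss. \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}. Ann. of Math. 165 (2007).
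\bibitem[Mor89]{Mor} S.~Morita. \emph{Families of Jacobian manifolds and characteristic classes of surface bundles. II}. Math. Proc. Cambridge Philos. Soc. 105 (1989).
\bibitem[Mor07]{Moy} T.~Moriyama. \emph{The mapping class group action on the homology of the configuration spaces of surfaces}. J. Lond. Math. Soc. 76 (2007).
\bibitem[PS23]{PS} M.~Palmer and A.~Souli\'e. \emph{Polynomiality of surface braid and mapping class group representations}. arXiv:2302.08827.
\bibitem[RWW17]{RWW} O.~Randal-Williams and N.~Wahl. \emph{Homological stability for automorphism groups}. Adv. Math. 318 (2017).
\bibitem[Sou20]{Sou1} A.~Souli\'e. \emph{Some computations of stable twisted homology for mapping class groups}. Comm. Algebra 48 (2020).
\bibitem[Sou22]{Sou2} A.~Souli\'e. \emph{Generalized Long-Moody functors}. Algebr. Geom. Topol. 22 (2022).
\bibitem[Ves18]{Ves} C.~Vespa. \emph{Extensions between functors from free groups}. Bull. Lond. Math. Soc. 50 (2018).
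\bibitem[Wei99]{Wei} M.~Weiss. \emph{Embeddings from the point of view of immersion theory. I}. Geom. Topol. 3 (1999).
\end{thebibliography}

\end{document}
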